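# Excluding infinite spin in the N-body problem through time rescaling to Heavy Ball dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two classical questions about limiting shapes for $N$ point masses in $\mathbb R^d$. The first is the Painlevé–Wintner problem, also called the problem of infinite spin: when a group of bodies collides, does its rescaled configuration converge to a single central configuration? The affirmative answers known to us assume that the limiting shape is nondegenerate or isolated. We remove these assumptions. For all $N$, $d$ and masses, and for total as well as partial collisions, the rescaled configuration has finite length and converges. The proof rescales time so that Newton's equations become a Heavy Ball system with an analytic potential. It applies to every attracting force $r^{-1-\alpha}$ with $\alpha\ge0$ and $\alpha\ne2$. At $\alpha=2$ the friction of the Heavy Ball system vanishes, and infinite spin does occur.

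The second question concerns large times. We show that every Newtonian motion whose mutual distances all tend to infinity has an expansion $At+Bt^{2/3}+o(t^{2/3})$, where $B$ is made of central configurations. This identifies the second term in the theorem of Marchal and Saari. The expansion extends to other exponents and to systems containing bound subsystems.

## 1. Introduction

### 1.1. Collisions

For masses $m_1,\dots,m_N>0$ and an exponent $\alpha\ge0$, consider
$$\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{r_{ij}^{2+\alpha}},\qquad q_i\in\mathbb R^d,\quad r_{ij}:=|q_i-q_j|. \tag{1.1}$$
Newton's law is the case $\alpha=1$, and $\alpha=0$ gives the logarithmic potential.

Let $K$ be a set of at least two bodies, with total mass $M$ and center of mass $\bar q_K$. The relative positions $x_i:=q_i-\bar q_K$ form a point $x$ of
$$E:=\Big\{x\in(\mathbb R^d)^K:\ \sum m_ix_i=0\Big\},\qquad \langle x,z\rangle:=\sum m_i\,x_i\cdot z_i .$$
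The norm $\|\cdot\|$ and all gradients refer to this inner product. On the set $\Omega\subset E$ of collision-free configurations, define
$$U(x):=\sum_{i<j}m_im_j\,u(|x_i-x_j|),\qquad F(x):=U(x)+\tfrac12\|x\|^2,$$
where $u(r)=r^{-\alpha}/\alpha$ if $\alpha>0$ and $u(r)=-\log r$ if $\alpha=0$. The critical points of $F$ are the *normalized central configurations*.

Each such point $\xi$ generates a solution $R(t)\xi$ that collides at $t=0$, where $\ddot R=-R^{-1-\alpha}$. We fix this function as follows:
$$\begin{aligned}&R(t)=\Big(\tfrac{(2+\alpha)^2}{2\alpha}\Big)^{1/(2+\alpha)}t^{\sigma},\quad \sigma:=\tfrac{2}{2+\alpha}, &&\text{if }\alpha>0,\\ &\dot R=\sqrt{-2\log R},\quad R(0+)=0, &&\text{if }\alpha=0\text{ and }t\text{ is small}.\end{aligned}\tag{1.2}$$

Suppose that the bodies in $K$ collide. After translating and reversing time, this happens as $t\downarrow0$. For a Newtonian total collision, it has been known since Sundman and Chazy [4, 24] that $x(t)/R(t)$ approaches the *set* of normalized central configurations. Sperling [22] treated partial collisions, and Barutello, Ferrario and Terracini [3] treated a class of potentials that includes $0\le\alpha<2$. This set is invariant under rotations, so the configuration might keep turning, or drift along a continuum of shapes. The Painlevé–Wintner problem [24] asks whether it must converge.

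Convergence is classical when the limiting shape is nondegenerate [4, 19], but degenerate central configurations exist [15]. Moeckel and Montgomery [14] proved convergence for planar total collisions whose limiting shape is isolated modulo rotations. Their theorem was extended to planar partial collisions [7, 23] and, in recent preprints, to total collisions in higher dimensions [16, 25]. All these results assume isolation. In the plane, the isolation of all central configurations is Smale's sixth problem [21]. It is known for four bodies [8] and for five bodies with generic masses [1], and is open in general.

Our approach comes from optimization. Attouch, Boţ, Hulett and Nguyen [2] observed that a logarithmic change of time converts a damping $a/t$ into a constant friction, at the price of a factor $b$ in front of the gradient. They used this to derive the asymptotics of Nesterov's dynamics from those of Polyak's Heavy Ball system. The same route is available here. For a Newtonian total collision, $y=x/R$ solves
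$$\ddot y+\frac{4}{3t}\dot y=\frac{2}{9t^2}\nabla F(y).$$
In the time $\tau=-\log R(t)$, this equation reads
$$y''-\tfrac12y'=\tfrac12\nabla F(y).$$
This is a Heavy Ball system for the analytic potential $-F$, with negative friction. For such systems, convergence depends neither on the sign of the friction nor on the structure of the critical set. In particular, there is no need to factor out rotations.

In Theorem 4.1 we prove that $x/R$ has finite length and converges at every collision, for all $\alpha\ge0$ with $\alpha\neq2$. To our knowledge, this is the first answer to the Painlevé–Wintner problem that needs no hypothesis on the central configurations.

> **Every colliding group of bodies converges, after rescaling, to a single central configuration, unless the force is the inverse cube.**

### 1.2. Expanding systems

The same question arises as $t\to+\infty$. A motion is *expansive* if all mutual distances tend to infinity. Building on Chazy [5] and Saari [18], Marchal and Saari [12] showed that Newtonian expansive motions satisfy
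$$q_i(t)=A_it+O(t^{2/3}).$$
Bodies with the same limiting velocity separate like $t^{2/3}$, and their shape approaches the set of central configurations. Wang and Yu [23] excluded infinite spin for such groups in the plane, again assuming isolation. In the converse direction, Polimeni and Terracini [17] constructed expansive motions with a prescribed term of order $t^{2/3}$.

In Theorem 5.1 we show that this term always exists. The theorem also allows bound subsystems, such as binaries, which then act as single point masses.

> **Every expansive Newtonian motion has the form $At+Bt^{2/3}+o(t^{2/3})$.**

### 1.3. Origin of the tools

From [2] we take the strategy of proving a theorem for a Heavy Ball system with a time scaling coefficient and then transferring it. We also take the form of the energy $W$ below. Logarithmic time itself is old in collision theory [19, 24].

The convergence argument of Section 2 is that of Łojasiewicz [11], in the second-order form due to Simon [20] and to Haraux and Jendoubi [9]. Forcing terms are treated as in [6, 10]. For constant $b$ and precompact trajectories, Theorem 2.2 is essentially contained in these works. Moeckel and Montgomery also use the Łojasiewicz inequality, on a center manifold of the reduced flow. Lemmas 3.2 and A.2 adapt the comparison method of [12], and Step 1 in Section 5 follows the pattern of von Zeipel's argument [13].

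Our contribution is to put the unreduced $N$-body problem into this framework and to verify its hypotheses in all the stated cases. The only substantial result used without proof is Lemma A.1. The comparison with recent preprints reflects the versions known to us and may not be exhaustive.

## 2. Heavy Ball dynamics with friction of either sign

In this section, $\Omega$ is any open subset of a Euclidean space. We study $C^2$ solutions $y:[\tau_0,+\infty)\to\Omega$, with $\tau_0\ge1$, of
$$y''+\Big(\lambda-\frac{b'(\tau)}{2b(\tau)}\Big)y'=b(\tau)\big(\nabla F(y)+g(\tau)\big). \tag{HB}$$
The letters $C$ and $c$ denote positive constants that do not depend on time.

> **Assumption (A).**
> - The constant $\lambda$ is nonzero.
> - The function $F:\Omega\to\mathbb R$ is real analytic, and all its sublevel sets are compact.
> - The function $b$ is positive and $C^1$, both $b$ and $b'/b$ are bounded, and $\int^{\infty}b=+\infty$.
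> - The function $g$ is continuous, and $\|g(\tau)\|\le C\tau^{-p}$ for some $p>1$.

Put $s:=\operatorname{sgn}\lambda$, and define the energies
$$T:=\frac{\|y'\|^2}{2b},\qquad W:=T-F(y).$$
Differentiating and using (HB) gives
$$W'=-2\lambda T+\langle g,y'\rangle. \tag{2.1}$$
Since $\|y'\|=\sqrt{2bT}\le C\sqrt T$, Young's inequality yields
$$sW'\le-|\lambda|T+C\tau^{-2p},\qquad |W'|\le C\,(T+\tau^{-2p}). \tag{2.2}$$

### 2.1. Integrability and compactness

**Proposition 2.1.** *Assume (A), and suppose that $sW$ does not tend to $-\infty$. Then:*

(i) *(integrability) $W$ has a finite limit, and $\int_{\tau_0}^\infty T<+\infty$.*

(ii) *(compactness) $y$ stays in a compact subset of $\Omega$, $T\to0$, and $F(y)$ tends to $F_\infty:=-\lim W$.*

*Proof.* (i) By (2.2), the function $sW+C\int_\tau^\infty r^{-2p}\,dr$ has derivative at most $-|\lambda|T$. It is nonincreasing and does not tend to $-\infty$. Both claims follow.

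(ii) Let $\Lambda:=1+\sup|W|$. Whenever $F(y)\ge\Lambda$, we have $T=W+F(y)\ge1$, and hence $\|y'\|\le CT$.

Suppose that $F(y)$ rises from $\Lambda$ to $\Lambda+1$ on an interval $[\tau_1,\tau_2]$ while staying between these values. Since $\nabla F$ is bounded on the compact set $\{F\le\Lambda+1\}$,
$$1\le C\int_{\tau_1}^{\tau_2}\|y'\|\le C\int_{\tau_1}^{\infty}T .$$
By (i), this is impossible for large $\tau_1$. Also by (i), there are arbitrarily large times at which $T<1$, and at these times $F(y)<\Lambda$. Therefore $F(y)<\Lambda+1$ for all large $\tau$, and $y$ stays in a compact set.

It follows that $T=W+F(y)$ and $T'=W'+\langle\nabla F(y),y'\rangle$ are bounded. A nonnegative integrable function with bounded derivative tends to zero. Thus $T\to0$ and $F(y)=T-W\to F_\infty$. ∎

### 2.2. Finite length and convergence rates

**Theorem 2.2.** *Assume (A), and suppose that $sW$ does not tend to $-\infty$. Then:*

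(i) *(trajectory convergence) $y$ has finite length and converges to a critical point $\xi\in\Omega$ of $F$.*

(ii) *(convergence rate) There is $\beta>0$ such that*
$$\|y(\tau)-\xi\|+\|y'(\tau)\|+\int_\tau^\infty\|y'\|=O\bigg(\Big(\int_{\tau_0}^\tau b\Big)^{-\beta}\bigg)\quad\text{as }\tau\to+\infty .$$

*Proof.* (i) We write $\nabla F$ for $\nabla F(y(\tau))$. By Proposition 2.1, the gradient and the Hessian of $F$ are bounded along $y$. From (HB),
$$\langle\nabla F,y'\rangle'=\langle\nabla^2F\,y',y'\rangle+b\|\nabla F\|^2+b\langle\nabla F,g\rangle-\Big(\lambda-\frac{b'}{2b}\Big)\langle\nabla F,y'\rangle .$$
Using $\|y'\|=\sqrt{2bT}$ and Young's inequality, we get
$$\langle\nabla F,y'\rangle'\ge\frac b2\|\nabla F\|^2-C\,(T+\tau^{-2p}). \tag{2.3}$$

Define
$$L:=s(W+F_\infty)-\eta\langle\nabla F,y'\rangle+C_1\tau^{1-2p},\qquad D:=T+b\|\nabla F\|^2+\tau^{-2p}.$$
Choose $\eta>0$ small and then $C_1$ large. Inequalities (2.2) and (2.3) give
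$$L'\le-cD<0. \tag{2.4}$$
By Proposition 2.1, $L\to0$. Consequently $L>0$.

The trajectory approaches the compact level set $\{F=F_\infty\}$. Cover this set by finitely many of the neighborhoods provided by Lemma A.1. We obtain $\theta<1$ such that
$$|F(y)-F_\infty|^\theta\le C\|\nabla F\|\qquad\text{for large }\tau .$$
The inequality persists when $\theta$ is increased, so we may assume that $\frac12<\frac{p}{2p-1}\le\theta<1$.

Let $Z:=\|\nabla F\|+\sqrt T+\tau^{-p}$, which is a bounded function. For large $\tau$,
$$L\le|F(y)-F_\infty|+T+C\|\nabla F\|\sqrt T+C_1\tau^{1-2p}\le CZ^{1/\theta}.$$
Here we used $1/\theta\le2$ for the two middle terms, and $2p-1\ge p/\theta$ for the last one.

Since $b$ is bounded, $\sqrt b\,Z\le C\sqrt D$. Together with $\|y'\|=\sqrt{2bT}$, this gives
$$\|y'\|\,L^\theta\le CD,\qquad b\,L^{2\theta}\le CD. \tag{2.5}$$
By (2.4) and the first inequality in (2.5), $\|y'\|\le-C\,(L^{1-\theta})'$. Therefore
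$$\int_\tau^\infty\|y'\|\le CL(\tau)^{1-\theta}, \tag{2.6}$$
and $y$ converges to a point $\xi\in\Omega$. Moreover, $\int^\infty b\|\nabla F\|^2<+\infty$ by (2.4), while $\int^\infty b=+\infty$. Hence $\nabla F(\xi)=0$.

(ii) By (2.2) and (2.4), $|W+F_\infty|\le C\int_\tau^\infty D\le CL$. Since $\xi$ is critical, (2.6) gives
$$|F(y)-F_\infty|\le C\|y-\xi\|^2\le CL^{2-2\theta}.$$
Thus $T=W+F(y)\le CL^{2-2\theta}$. All three quantities in (ii) are therefore $O(L^{1-\theta})$.

Finally, (2.4) and the second inequality in (2.5) give $(L^{1-2\theta})'\ge cb$. Integration proves the claim with $\beta=(1-\theta)/(2\theta-1)$. ∎

## 3. Connection with the N-body problem

We return to the notation of Section 1.1. The relative configuration of a set $K$ of bodies solves
$$\ddot x=\nabla U(x)+f(t), \tag{3.1}$$
where $f(t)\in E$ is the acceleration caused by the other bodies, minus its mass-weighted mean over $K$. In this section, $f$ may be any continuous function with values in $E$. The internal energy satisfies
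$$h:=\tfrac12\|\dot x\|^2-U(x),\qquad \dot h=\langle f,\dot x\rangle .$$

The function $F$ is analytic on $\Omega$. Its sublevel sets are compact, because
$$F(x)=\sum_{i<j}m_im_j\Big(u(|x_i-x_j|)+\frac{|x_i-x_j|^2}{2M}\Big)$$
and $u(r)+r^2/(2M)$ tends to $+\infty$ both as $r\to0$ and as $r\to+\infty$.

We treat two limits at once. We set $\epsilon=-1$ for the limit $t\downarrow0$, and $\epsilon=+1$ for the limit $t\to+\infty$. In the second case we assume $\alpha>0$.

### 3.1. The change of time

Define
$$\tau:=\epsilon\log R(t),\qquad x(t)=R(t)\,y(\tau),\qquad b:=\frac1{R^\alpha\dot R^2}.$$
By (1.2), $b=\alpha/2$ if $\alpha>0$, and $b=1/(2\tau)$ if $\alpha=0$.

In either limit, $\tau\to+\infty$ and $\tau$ is comparable to $|\log t|$. For $\alpha=0$ this follows from
$$t\le R(t)\le Ct^{2/3}\qquad\text{for small }t, \tag{3.2}$$
which is a consequence of $1\le\dot R\le CR^{-1/2}$.

Since $\dot\tau=\epsilon\dot R/R$ and $\ddot R=-R^{-1-\alpha}$, we have
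$$\dot x=\dot R\,(y+\epsilon y'),\qquad R^{1+\alpha}\ddot x=-(y+\epsilon y')+\frac1b\,(y''+\epsilon y'). \tag{3.3}$$
Also $R^{1+\alpha}\nabla U(x)=\nabla U(y)$. Hence (3.1) is equivalent to
$$y''+\epsilon(1-b)\,y'=b\,\big(\nabla F(y)+R^{1+\alpha}f\big).$$
For both forms of $b$, one checks that $\epsilon(1-b)=\epsilon(1-\alpha/2)-b'/(2b)$.

To compare the energies, put $\mu:=0$ if $\alpha>0$, and $\mu:=\sum_{i<j}m_im_j$ if $\alpha=0$. Then $R^\alpha U(x)=U(y)+\mu\tau$, so
$$R^\alpha h=\frac1{2b}\|y+\epsilon y'\|^2-U(y)-\mu\tau .$$
Expanding the square completes the proof of the following statement.

**Proposition 3.1.** *The curve $x$ solves (3.1) if and only if $y$ solves (HB) with the above $b$ and with*
$$\lambda=\epsilon\Big(1-\frac\alpha2\Big),\qquad g=R^{1+\alpha}f .$$
*In that case,*
$$W=R^\alpha h+\mu\tau-\frac1{2b}\Big(\|y\|^2+\epsilon\,(\|y\|^2)'\Big)-\frac12\|y\|^2. \tag{3.4}$$

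### 3.2. Carrying the convergence theorem over

We first give a criterion for the boundedness of $y$.

**Lemma 3.2.** *Let $x$ solve (3.1) with $f=O(R^{-1-\alpha})$. Suppose that $x\to0$ if $\epsilon=-1$, and that $x=o(t)$ if $\epsilon=+1$. Then $x=O(R)$.*

*Proof.* We work on $(0,t_1]$ or on $[t_1,+\infty)$, respectively. Let $\Phi$ be the function of Lemma A.2, and take $\Lambda\ge1$ with $\Phi(x(t_1))\le\Lambda R(t_1)$. For $\eta>0$, consider
$$\psi(t):=\Phi(x(t))-\Lambda R(t)-\eta t .$$
We have $\psi(t_1)<0$. At the other end of the interval, $\psi$ tends to $0$ or to $-\infty$. So if $\psi$ is positive somewhere, it has a positive maximum at an interior time $t_*$.

Let $(S,e)$ realize $\Phi(x(t_*))$, and put $\ell(t):=e\cdot(\bar x_S(t)-\bar x_{K\setminus S}(t))$. Then $\ell\le\Phi(x)$, with equality at $t_*$. Hence the $C^2$ function $\ell-\Lambda R-\eta t$ also has a maximum at $t_*$, and
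$$\ddot\ell(t_*)\le\Lambda\ddot R(t_*)=-\Lambda R(t_*)^{-1-\alpha}.$$

On the other hand, only $f$ and the forces between $S$ and $K\setminus S$ contribute to $\ddot\ell$. Since $\Phi(x(t_*))\ge R(t_*)$, Lemma A.2 shows that these two sets of bodies are at distance at least $cR(t_*)$. Thus
$$\ddot\ell(t_*)\ge-C_0R(t_*)^{-1-\alpha},$$
where $C_0$ does not depend on $\Lambda$ or $\eta$. For $\Lambda>C_0$ this is a contradiction, so $\psi\le0$. Letting $\eta\downarrow0$ gives $\max_i|x_i|\le\Phi(x)\le\Lambda R$. ∎

For $\beta>0$, write
$$\omega(t):=|\log t|^{-\beta}\ \text{ if }\alpha>0,\qquad \omega(t):=(\log|\log t|)^{-\beta}\ \text{ if }\alpha=0 .$$

**Theorem 3.3.** *Let $\alpha\ne2$, and let $x$ solve (3.1). Suppose that, in the limit under consideration and for some $p>1$,*
$$R^{1+\alpha}f=O(|\log t|^{-p}),\qquad x=O(R),\qquad R^\alpha h=O(1).$$
*Then there are a normalized central configuration $\xi$ and an exponent $\beta>0$ such that*
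$$x/R=\xi+O(\omega),\qquad \dot x/\dot R=\xi+O(\omega).$$
*Moreover, the curve $x/R$ has length $O(\omega(t))$ between time $t$ and the limit.*

*Proof.* Assumption (A) holds by Proposition 3.1, because $\alpha\ne2$. Both $y$ and $R^\alpha h$ are bounded. We integrate (3.4) over $[\tau,\tau+1]$, using integration by parts for the term containing $(\|y\|^2)'$. This gives
$$\int_\tau^{\tau+1}W=O(1)\ \text{ if }\alpha>0,\qquad \int_\tau^{\tau+1}W=O(\tau)\ \text{ if }\alpha=0. \tag{3.5}$$

If $\alpha>0$, it follows at once that $sW$ does not tend to $-\infty$.

If $\alpha=0$, then $\lambda=-1$, and we must exclude $W\to+\infty$. By (2.2) and $T\ge W+\min F$,
$$W'\ge T-C\ge W-C'.$$
So $W\to+\infty$ would force $W\ge ce^\tau$ for large $\tau$, which contradicts (3.5).

Theorem 2.2 now applies. The integral $\int^\tau b$ is comparable to $\tau$ if $\alpha>0$, and to $\log\tau$ if $\alpha=0$. The estimate for $\dot x$ follows from (3.3). ∎

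## 4. Convergence at collisions

**Theorem 4.1.** *Let $\alpha\ge0$ with $\alpha\ne2$, and let $q$ solve (1.1) on $(0,t_0]$. Let $K$ be a set of at least two bodies such that*
$$\lim_{t\downarrow0}r_{ij}(t)=0\quad(i,j\in K),\qquad \inf_{0<t\le t_0}r_{ij}(t)>0\quad(i\in K,\ j\notin K).$$
*Then there are a point $q^*\in\mathbb R^d$, a normalized central configuration $\xi$ of the masses in $K$, and $\beta>0$ with the following properties.*

(i) *(convergence) For $i\in K$, as $t\downarrow0$,*
$$q_i(t)=q^*+R(t)\big(\xi_i+O(\omega(t))\big),\qquad \dot q_i(t)=\dot R(t)\big(\xi_i+O(\omega(t))\big).$$

(ii) *(finite spin) The normalized configuration $x/\|x\|$ has length $O(\omega(t))$ on $(0,t]$. So does each direction $(q_i-q_j)/r_{ij}$ with $i\ne j$ in $K$.*

The hypothesis holds for $K=\{1,\dots,N\}$ at a total collision. At any other collision singularity, it holds for each of the groups that collide at that instant.

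*Proof.* The forces exerted on $K$ by the other bodies are bounded. Hence $f$ is bounded, and $R^{1+\alpha}f$ decays exponentially in $\tau$. Lemma 3.2 gives $x=O(R)$. To apply Theorem 3.3, it remains to bound $R^\alpha h$.

Put $I:=\|x\|^2$ and $J(t):=\int_t^{t_0}\|\dot x\|^2$. From $\dot h=\langle f,\dot x\rangle$ we get
$$|h(t)|\le C\big(1+\sqrt{J(t)}\big). \tag{4.1}$$
Since $\langle\nabla U(x),x\rangle=-\alpha U(x)-\mu$, the Lagrange–Jacobi identity reads
$$\tfrac12\ddot I=\Big(1-\frac\alpha2\Big)\|\dot x\|^2+\alpha h-\mu+\langle f,x\rangle .$$
We integrate it over $[t,t_0]$. Using (4.1) and the monotonicity of $J$, we obtain
$$\Big|\Big(1-\frac\alpha2\Big)J(t)+\tfrac12\dot I(t)\Big|\le C\big(1+\sqrt{J(t)}\big).$$
Now average over $[t/2,t]$, and let $\bar J$ denote the mean of $J$ on this interval. Jensen's inequality gives
$$\Big|1-\frac\alpha2\Big|\,\bar J\le\frac{|I(t)-I(t/2)|}{t}+C\big(1+\sqrt{\bar J}\big).$$
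As $\alpha\neq2$ and $I=O(R^2)$, it follows that $J(t)\le\bar J\le C(1+R^2/t)$. By (4.1),
$$R^\alpha|h|\le C\big(R^\alpha+R^{1+\alpha}t^{-1/2}\big).$$
The right side is bounded. For $\alpha>0$ this is because $R^{1+\alpha}$ is a multiple of $t^{2-\sigma}$ with $\sigma<1$. For $\alpha=0$ it follows from (3.2). Thus Theorem 3.3 applies.

(i) The center of mass $\bar q_K$ has bounded acceleration. So its velocity is bounded, and $\bar q_K=q^*+O(t)$ for some $q^*$. By concavity of $R$, we have $t/R\le1/\dot R$, and $1/\dot R=O(\omega)$ by (1.2). Adding $\bar q_K$ to the expansion of $x$ proves (i).

(ii) The maps $y\mapsto y/\|y\|$ and $y\mapsto(y_i-y_j)/|y_i-y_j|$ are Lipschitz near $\xi\in\Omega$. The claim follows from the length estimate for $y=x/R$. ∎

**Remark 4.2 (the exponent $\alpha=2$ must be excluded).** Let $\alpha=2$ and $d\ge2$. Identify a plane in $\mathbb R^d$ with $\mathbb C$, and let $\xi\in\mathbb C^N$ minimize $F$ among planar configurations. For real $k\neq0$, put
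$$z(t):=\big(\tfrac14+k^2\big)^{-1/4}\,t^{1/2+\mathrm ik}.$$
Then $\ddot z=-(\frac14+k^2)\,t^{-2}z=-z/|z|^4$, so $q=z(t)\xi$ solves (1.1). This solution turns through the angle $k\log t$, which is unbounded both at the total collision $t\downarrow0$ and as $t\to+\infty$. Hence, for $d\ge2$, $\alpha\ge0$ and any choice of $N\ge2$ masses, collisions with infinite spin exist if and only if $\alpha=2$.

## 5. Convergence in expanding systems

**Theorem 5.1.** *Let $\alpha>0$ with $\alpha\ne2$, and let $q$ solve (1.1) on $[t_0,+\infty)$. Assume one of the following conditions.*

(a) *The motion is expansive.*

(b) *There is $p>1/2$ such that each pair $i\ne j$ satisfies either $\liminf_{t\to\infty} r_{ij}/t^\sigma>0$ or $r_{ij}=O\big(t^\sigma(\log t)^{-p}\big)$.*

*Then there are $A,B\in(\mathbb R^d)^N$ and $\beta>0$ such that*
$$q_i(t)=A_it+R(t)\big(B_i+O((\log t)^{-\beta})\big)\qquad\text{as }t\to+\infty. \tag{5.1}$$

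*Call a class a maximal set of bodies with the same $A_i$. In case (a), the restriction of $B$ to a class is a normalized central configuration, or zero if the class has one element. Within each class, the curve $x/R$ has finite length.*

*In case (b), the same holds once each group of bodies linked by the second alternative is replaced by its total mass, placed at its center of mass.*

*Proof.* We may assume $t_0>1$.

**Step 1: limiting velocities in case (a).** In this step, $U$ is the potential of the whole system. Since $U(q)\to0$, conservation of energy shows that $\dot q$ is bounded. Hence $w:=q/t$ is bounded.

The function $v:=\dot q-w$ satisfies $\dot v=\nabla U(q)-v/t$. Using $\langle\nabla U(q),q\rangle=-\alpha U(q)$, we find
$$\frac{d}{dt}\Big[t^2\Big(\tfrac12\|v\|^2-U(q)\Big)\Big]=(\alpha-2)\,t\,U(q).$$
Integrating, dividing by $t^2$ and using $U(q)\to0$, we obtain $v\to0$.

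Among the limit points of $w$, choose one, $A$, with the largest number of distinct components. Define the classes by means of $A$. Let $\Pi$ be the linear map that replaces the position of each body by the center of mass of its class, so that $\Pi A=A$.

Suppose that $w$ does not converge to $A$. Choose $\delta>0$ smaller than $\limsup\|w-A\|$, and so small that components from different classes remain uniformly separated on the closed ball of radius $\delta$ about $A$. There are times $t_n<t_n'$, tending to infinity, such that:

- $w(t_n)\to A$;
- $w$ stays in that ball on $[t_n,t_n']$;
- $w(t_n')\to A'$, where $\|A'-A\|=\delta$.

The limit point $A'$ separates different classes. By the choice of $A$, it must be constant on each class, so $\Pi A'=A'$.

The forces within a class cancel in $\Pi\ddot q$. Hence $\|\Pi\ddot q\|\le Ct^{-1-\alpha}$ on $[t_n,t_n']$, and $\Pi\dot q(t_n')-\Pi\dot q(t_n)\to0$. Since $v\to0$, this gives $\Pi A'=\Pi A$. Thus $A'=A$, a contradiction. We conclude that $q/t\to A$ and $\dot q\to A$.

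**Step 2: the expansion in case (a).** Let $K$ be a class, with common velocity $A_K$. For large $t$, its distance from the other bodies is at least $ct$. So $\bar q_K$ has acceleration $O(t^{-1-\alpha})$ and velocity $A_K+O(t^{-\alpha})$. Since $\sigma>\max\{0,1-\alpha\}$, there is $\delta>0$ with
$$\bar q_K=A_Kt+O(t^{\sigma-\delta}). \tag{5.2}$$
This settles the classes with one element.

For a larger class, $x$ solves (3.1) with $f=O(t^{-1-\alpha})$. Thus $R^{1+\alpha}f=O\big(t^{-(1-\sigma)(1+\alpha)}\big)$. By Step 1, $\dot x\to0$ and $x=o(t)$, so Lemma 3.2 gives $x=O(R)$.

Moreover, $h\to0$ and $\dot h=\langle f,\dot x\rangle=O(t^{-1-\alpha})$. Hence $h=O(t^{-\alpha})$ and $R^\alpha h\to0$. Theorem 3.3 and (5.2) now prove the assertions in case (a).

**Step 3: case (b).** By the triangle inequality, the second alternative in (b) defines an equivalence relation. Let $G_k$ be its groups, with masses $M_k$ and centers of mass $Q_k$. For large $t$, the groups have diameters $O(R(\log t)^{-p})$, and their mutual distances are at least $cR$.

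Put $\varphi(z):=z/|z|^{2+\alpha}$. For $i\in G_k$ and $j\in G_l$, expand $\varphi(q_j-q_i)$ about $Q_l-Q_k$. The linear terms cancel when summed with the weights $m_im_j$, and $D^2\varphi(z)=O(|z|^{-3-\alpha})$. Therefore
$$\ddot Q_k=\sum_{l\ne k}M_l\,\varphi(Q_l-Q_k)+O\big(R^{-1-\alpha}(\log t)^{-2p}\big). \tag{5.3}$$
In particular, $\ddot Q_k=O(|\ddot R|)$. Integrating twice, we find vectors $A_k$ with
$$\dot Q_k=A_k+O(\dot R),\qquad Q_k=A_kt+O(R).$$

Collect the groups with the same $A_k$ into a class. Different classes separate linearly in $t$, so (5.2) holds as before. If a class contains at least two groups, let $x$ be the relative configuration of their centers. By (5.3), $x$ solves (3.1) for the masses $M_k$, with
$$R^{1+\alpha}f=O\big((\log t)^{-2p}\big),\qquad 2p>1 .$$
We have $x=O(R)$ and $\dot x=O(\dot R)$, and the mutual distances in $x$ are at least $cR$. Hence $R^\alpha h=O(1)$, and Theorem 3.3 applies.

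Finally, $q_i-Q_k=O(R(\log t)^{-p})$ for $i\in G_k$. Taking $\beta\le p$ gives (5.1). ∎

**Remark 5.2.** For $\alpha=1$, Theorem 5.1 shows in particular that along every completely parabolic motion, $t^{-2/3}q(t)$ converges to one central configuration. The exponent $\beta$ in Theorems 4.1 and 5.1 comes from the Łojasiewicz inequality, and we do not claim that it is optimal. We make no claim about oscillatory motions that violate (b), or about the finiteness of central configurations.

## Appendix A. Auxiliary results

The first lemma is the gradient inequality of Łojasiewicz [11].

**Lemma A.1.** *Let $F$ be real analytic near a point $\xi$ of a Euclidean space. Then there are $\theta\in(0,1)$, $C>0$ and a neighborhood of $\xi$ on which*
$$|F(z)-F(\xi)|^\theta\le C\|\nabla F(z)\| .$$

The second lemma splits a configuration into two well-separated parts. For a nonempty set $S\subset K$, write $m_S$ for its mass and $\bar x_S$ for its center of mass.

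**Lemma A.2.** *For $x\in E$, let*
$$\Phi(x):=\max\big\{e\cdot(\bar x_S-\bar x_{K\setminus S}):\ \emptyset\ne S\subsetneq K,\ e\in\mathbb R^d,\ |e|=1\big\}.$$
*Then $\Phi$ is continuous, and $\max_i|x_i|\le\Phi(x)\le2\max_i|x_i|$. If $(S,e)$ attains the maximum, then*
$$|x_i-x_j|\ge\frac{m_i+m_j}{M}\,\Phi(x)\qquad\text{for all }i\in S,\ j\in K\setminus S .$$

*Proof.* Continuity and the upper bound are clear. The lower bound follows by taking $S=\{i\}$, for which $\bar x_S-\bar x_{K\setminus S}=Mx_i/(M-m_i)$.

Now let $(S,e)$ be a maximizer. Put $S':=K\setminus S$, $a:=e\cdot\bar x_S$, $a':=e\cdot\bar x_{S'}$ and $z_i:=e\cdot x_i$, so that $\Phi=a-a'$.

Let $i\in S$, and suppose first that $S\ne\{i\}$. Moving $i$ from $S$ to $S'$ cannot increase $a-a'$, which means that
$$\frac{m_i(a-z_i)}{m_S-m_i}\le\frac{m_i(z_i-a')}{m_{S'}+m_i}.$$
Equivalently,
$$z_i-a'\ge\frac{m_{S'}+m_i}{M}\,\Phi .$$
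The last inequality also holds, with equality, when $S=\{i\}$. By symmetry, $a-z_j\ge(m_S+m_j)\Phi/M$ for $j\in S'$. Adding the two inequalities gives $z_i-z_j\ge(m_i+m_j)\Phi/M$. ∎
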